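# The homeomorphism problem for 4-manifolds with finite fundamental group

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give one algorithm that decides homeomorphism for all closed topological 4-manifolds with finite fundamental group, orientable or not. A version relative to the boundary also holds. In the other direction, we construct a single finitely presented group, with solvable word problem, for which the homeomorphism problem for closed 4-manifolds with that fundamental group is undecidable.

## 1. Introduction

Markov [Ma] proved that homeomorphism of closed 4-manifolds is undecidable. Kegel, Li and Ren [KLR] recently showed that even $\#_7(S^2\times S^2)$ cannot be recognised. These proofs work by varying the fundamental group.

To my knowledge, the best positive results are those of Bastl et al. [B+]:

- Homeomorphism of closed **simply connected** topological 4-manifolds is decidable (their Theorem 7.1).
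- Stable diffeomorphism of closed oriented smooth 4-manifolds is decidable in several cases. For finite fundamental groups they need a cyclic Sylow 2-subgroup or non-spin universal covers (their Theorems 8.3 and 8.4).

Complete homeomorphism invariants are known in some further cases. These include oriented manifolds with finite cyclic group [HK], non-orientable manifolds with group $\mathbb Z/2$ [HKT], and simply connected manifolds with boundary [Bo]. No such classification is known for general finite groups, and stably diffeomorphic manifolds with equal Euler characteristics need not be homotopy equivalent [KrS].

Throughout, 4-manifolds are compact and connected.

**Theorem A.** *There is an algorithm that takes two closed topological 4-manifolds with finite fundamental groups and decides whether they are homeomorphic. If they are oriented, it also decides whether there is an orientation-preserving homeomorphism.*

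*Likewise, there is an algorithm that takes two topological 4-manifolds with finite fundamental groups and a PL homeomorphism between their boundaries, and decides whether it extends to a homeomorphism.*

The group is not fixed in advance, and the manifolds need not be orientable or smoothable. The input format of §2 covers every such manifold. It accepts triangulations and the Kirby diagrams of [B+].

**Theorem B.** *In each setting of Theorem A, stable homeomorphism is decidable. For triangulated inputs, stable diffeomorphism and smooth s-cobordism are also decidable.*

The next result answers Question 1.5 of [B+].

**Theorem C.** *There are a finitely presented group $\pi$ with solvable word problem, and a computable sequence $M_0,M_1,\dots$ of closed oriented triangulated 4-manifolds, all with fundamental group $\pi$, such that it is undecidable whether $M_n$ is homeomorphic to $M_0$. The same holds for diffeomorphism, stable diffeomorphism and homotopy equivalence.*

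**Method.** Kreck [Kr] reduces the existence of an s-cobordism to an obstruction being "elementary". We show that this property is decidable (§3) and give a formula for the obstruction (§4). We then compute a finite list of cobordisms that suffices, first in the PL category (§5) and then topologically (§6). No bound on the running time is claimed.

Two ideas come from the high-dimensional work of Nabutovsky and Weinberger [NW]: combining surgery with the Grunewald–Segal algorithms, and using group homology to prove undecidability.

## 2. Conventions and input

Write $H=S^2\times S^2$, and $kH$ for the connected sum of $k$ copies. We identify the PL and smooth categories in dimensions at most 6.

We use the following facts about topological 4-manifolds [FQ, FNOP], together with transversality.

- Locally flat balls are unique up to isotopy and reflection (the disc theorem).
- Every isometry between the intersection forms of closed oriented simply connected 4-manifolds with equal Kirby–Siebenmann invariants $\mathrm{ks}$ is realised by a homeomorphism. For even forms, $\mathrm{ks}\equiv\mathrm{sign}/8 \pmod 2$.
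- A 5-dimensional s-cobordism with finite fundamental group is a topological product.
- If $\mathrm{ks}(M)=0$, then some $M\#kH$ is smoothable.

PL maps are encoded by rational data. To *search* means to enumerate finite objects together with finite certificates of the required properties. We search only for objects known to exist.

For a finite complex with finite fundamental group $\pi$, coset enumeration gives $\pi$ and the universal cover. Hence $\pi_2$ is computable as a $\mathbb Z\pi$-module.

**Definition.** A *description* of a topological 4-manifold $M$ is a triangulated 4-manifold $X$ together with a PL map $x\colon\bigvee_r S^2\to X$, subject to the following condition. There are a closed simply connected spin topological 4-manifold $E$ and a homeomorphism $X\cong M\#E$, under which $x$ is homotopic to a homotopy equivalence onto the punctured summand $E$. We identify $\partial M$ with $\partial X$.

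A triangulation is a description with $r=0$. Every $M$ has a description: take for $E$ the sum of $\mathrm{ks}(M)\in\{0,1\}$ copies of the $E_8$-manifold and enough copies of $H$.

A Kirby diagram in the sense of [B+] can be converted to a description. Compute its form and $\mathrm{ks}$ as in [B+]. Then search for such an $E$ and an isometry from the form of $M\#E$ to that of a connected sum $X$ of copies of $\pm\mathbb{CP}^2$, $\pm K3$ and $H$.

**Reduction to non-empty boundary.** Removing a PL ball from a description of $M$ gives a description of $M$ minus a ball. By the disc theorem, two closed manifolds are homeomorphic if and only if one of the two identifications of the resulting boundary spheres extends. Prescribing orientations selects one identification. The same reduction applies to Theorem B; for s-cobordisms, drill out an arc.

So in §§4–6 the two manifolds have a common boundary $P\neq\emptyset$, and **all homeomorphisms and cobordisms between them are relative to $P$**. We fix a base point in $P$ and a local orientation there.

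## 3. Deciding whether an obstruction is elementary

Let $\pi$ be finite and let $w\colon\pi\to\{\pm1\}$ be a homomorphism. Let $\Lambda=\mathbb Z\pi$, with involution $\bar g=w(g)g^{-1}$. Modules are right modules, and $*$ denotes conjugate transpose. The hyperbolic form $\mathcal H_m=\Lambda^m\oplus\Lambda^m$ is given by
$$\lambda((x,\xi),(y,\eta))=x^*\eta+\xi^*y,\qquad \mu(x,\xi)=[x^*\xi]\in\Lambda/\{a-\bar a\}.$$

Let $U_m$ be its isometry group, and let $U=\bigcup U_m$. Put $h(\alpha)=\mathrm{diag}(\alpha,(\alpha^*)^{-1})$, and let $\sigma$ interchange the first hyperbolic pair of basis vectors. The group $TU$ consists of the isometries that preserve $\Lambda^m\oplus0$ and restrict to a simple isomorphism of it. The group $RU$ is generated by $TU$ and $\sigma$.

The group $RU$ contains the flips of all the hyperbolic pairs. It therefore contains all maps
$$(x,\xi)\mapsto(x,\ \xi+(C-C^*)x).\tag{1}$$

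A based half-rank summand of $\mathcal H_m$ is given by a split injection $j=\binom{\alpha}{\beta}\colon\Lambda^m\to\mathcal H_m$. Put $i_s=\binom{I}{0}\colon\Lambda^s\to\mathcal H_s$. Following [Kr, §6], call $j$ *elementary* if, for some $s$ and some $A\in RU\cap U_{m+s}$, the upper block of $A(j\oplus i_s)$ is a simple isomorphism.

**Proposition 3.1.** *There is an algorithm that, given $\pi$, $w$ and $j$, decides whether $j$ is elementary.*

We use two algorithms of Grunewald and Segal [GS]. Let $\mathbf G\le GL_n$ be an algebraic group given by rational equations. Let $\Gamma_0\le\mathbf G(\mathbb Z)$ have decidable membership and explicitly bounded index.

- **(GS1)** Given a rational representation of $\mathbf G$ and two rational vectors, one can decide whether an element of $\Gamma_0$ takes one to the other, and find such an element.
- **(GS2)** One can compute a finite generating set of $\Gamma_0$.

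Identify $\mathcal H_m$ with $\mathbb Z^n$, where $n=2m|\pi|$. Elements $g\in\pi$ act by permutation matrices $\rho(g)$. The coefficient of $1$ in $\lambda$ is a bilinear form whose matrix $J$ is a signed permutation matrix. The isometry group of $\lambda$ is
$$\Gamma=\{A\in GL_n(\mathbb Z): A\rho(g)=\rho(g)A\text{ for all }g,\ A^TJA=J\}.$$

The value $\lambda(v,v)$ determines $\mu(v)$ except for its $\mathbb Z/2$-valued coefficients, and these depend only on $v$ modulo 2. So $U_m$ contains the level 2 congruence subgroup of $\Gamma$. Thus (GS1) and (GS2) apply to $U_m$ and to the stabiliser of $j$ in $U_m$.

We also need defining relations for $U_m$, which we get from classical reduction theory. For a positive definite matrix $S$, write $S\cdot\gamma=\gamma^TS\gamma$. For an integer $c\geq 2$, let $\mathfrak S_c$ be the set of matrices $u^Tdu$, where

- $u$ is upper unitriangular with $|u_{ij}|<c$, and
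- $d$ is diagonal with $0<d_i<c\,d_j$ for $i<j$.

These sets are open and semialgebraic, and they exhaust the positive definite matrices. By Hermite reduction, $\mathfrak S_{2^n}$ meets every $GL_n(\mathbb Z)$-orbit.

The next lemma is Siegel's finiteness theorem. We include a proof to show that it is effective.

**Lemma 3.2.** *From $n$ and $c$ one can compute a bound for the entries of all $\gamma\in GL_n(\mathbb Z)$ with $\mathfrak S_c\cdot\gamma\cap\mathfrak S_c\ne\emptyset$.*

*Proof.* All implied constants are computable from $n$ and $c$. Let $S=u^Tdu$ and $S\cdot\gamma=u'^Td'u'$ lie in $\mathfrak S_c$. The matrices $u^{\pm1}$ are bounded and $d_i\lesssim d_j$ for $i\le j$. Hence $S\asymp d$ as quadratic forms, and likewise $S\cdot\gamma\asymp d'$. Therefore
$$d_i\gamma_{ij}^2\lesssim d'_j.\tag{2}$$

Since $\gamma$ is invertible, for each $k$ there are $i\ge k\ge j$ with $\gamma_{ij}\neq0$. This gives $d_k\lesssim d_i\lesssim d'_j\lesssim d'_k$. By symmetry, $d_k\asymp d'_k$.

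Divide the indices into blocks by cutting between $k$ and $k+1$ whenever $\gamma_{ij}=0$ for all $i>k\ge j$. Then $\gamma$ is block upper triangular. Where there is no cut, (2) gives $d_{k+1}\lesssim d_k$. So the $d_i$ within a block are comparable, and (2) bounds the diagonal blocks of $\gamma$.

The matrix $d^{1/2}u\gamma u'^{-1}d'^{-1/2}$ is orthogonal and block upper triangular, hence block diagonal. So $u\gamma u'^{-1}$ is block diagonal with bounded blocks. This bounds $\gamma$. ∎

**Lemma 3.3.** *One can compute a finite presentation of $U_m$ whose generators are explicit matrices.*

*Proof.* By Reidemeister–Schreier it suffices to treat $\Gamma$. This group acts on
$$\mathcal X=\{S>0: S\cdot\rho(g)=S\text{ for all }g,\ S^{-1}\cdot J=S\}.$$
Since $\rho(g)$ and $J$ are orthogonal, the logarithm identifies $\mathcal X$ with a vector space. So $\mathcal X$ is contractible.

Define the *type* of $\gamma\in GL_n(\mathbb Z)$ to be $(\rho',J')=(\gamma^{-1}\rho\gamma,\gamma^TJ\gamma)$. The type determines the coset $\Gamma\gamma$. Put $c=2^n$, and suppose $S\in\mathcal X$ and $S'=S\cdot\gamma\in\mathfrak S_c$. Then
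$$S'\cdot\rho'(g)=S',\qquad S'^{-1}\cdot J'=S'.$$
If $\omega$ is the order-reversing permutation matrix, then $S'^{-1}\cdot\omega\in\mathfrak S_{c'}$ for a computable $c'\geq c$. So Lemma 3.2 bounds the entries of $\rho'$ and $J'$.

Use (GS1) for $GL_n(\mathbb Z)$ to find $\gamma_1,\dots,\gamma_t$ realising all types within this bound. For $C\ge c$ put
$$\Omega_C=\mathcal X\cap\bigcup_i\mathfrak S_C\cdot\gamma_i^{-1}.$$
By Hermite reduction, $\Omega_c\cdot\Gamma=\mathcal X$.

The set $\Omega_c$ has finitely many components, and every compact subset of $\mathcal X$ lies in some $\Omega_C$. So for large $C$, the set $\Omega_c$ lies in a single component $\Omega$ of $\Omega_C$. Emptiness and connected components of semialgebraic sets are computable [BPR], so we can find $C$ and $\Omega$. Using Lemma 3.2 again, we compute the finite set
$$\mathcal D=\{A\in\Gamma:\Omega\cdot A\cap\Omega\ne\emptyset\}.$$

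The translates of the open path-connected set $\Omega$ cover the simply connected space $\mathcal X$. By Macbeath's theorem [BH, I.8.10], $\Gamma$ is presented by the generators $\mathcal D$ and all relations $AA'=A''$ that hold among them. ∎

**Lemma 3.4.** *Let $j=\binom\alpha\beta$ and $j_0=\binom{I}{\alpha^*\beta}$. Then $j$ is elementary if and only if $Aj=j_0$ for some $A\in RU\cap U_m$.*

*Proof.* Sufficiency is clear. Conversely, suppose $A\in RU\cap U_{m+s}$ and $A(j\oplus i_s)$ has simple upper block $\alpha'$. Composing with $h(\alpha'^{-1})$, we may assume $A(j\oplus i_s)=\binom I\psi$.

This map and $j_0\oplus i_s$ pull back the same $\lambda$ and $\mu$. So their lower blocks differ by a matrix of the form $C-C^*$. Composing with a map (1), we may assume $A(j\oplus i_s)=j_0\oplus i_s$.

Now $A$ fixes the image $L$ of $i_s$ pointwise. It therefore induces an isometry $A_0$ of $L^\perp/L=\mathcal H_m$, and $A_0j=j_0$. The isometry $(A_0\oplus1)^{-1}A$ is the identity on $L$ and on $L^\perp/L$. Hence it preserves $\Lambda^{m+s}\oplus0$ and is unitriangular there. It lies in $TU$, so $A_0\in RU$. ∎

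*Proof of Proposition 3.1.* Stabilise so that $m\ge10$.

The unitary Whitehead lemma [Ba, §3] says that $[U,U]$ is generated by the block unitriangular isometries and the $h(\alpha)$ with $\alpha$ elementary. Thus $RU$ is generated by $[U,U]$, $\sigma$ and the $h(\pm g)$ for $g\in\pi$.

The map $H_1(U_m)\to H_1(U_{m+1})$ is an isomorphism when $m>\mathrm{usr}(\Lambda)+4$ ([MvdK]; we use the range in [Fr, Theorem B]). The unitary stable rank $\mathrm{usr}(\Lambda)$ is at most 3 for finite $\pi$ (see [CS, §7] and [Fr, §3]). Therefore
$$U/RU=H_1(U_m)/\langle\sigma,\ h(\pm g)\rangle.$$
By Lemma 3.3 we can compute this finitely generated abelian group. We find the class of any element of $U_m$ by searching for a word that represents it.

Use (GS1) to decide whether some $A_1\in U_m$ satisfies $A_1j=j_0$. If there is none, $j$ is not elementary. Otherwise use (GS2) to find generators $B_1,\dots,B_t$ of the stabiliser of $j$. By Lemma 3.4, $j$ is elementary exactly when $[A_1]$ lies in the subgroup of $U/RU$ generated by the $[B_i]$. This is decided by integer linear algebra. ∎

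## 4. The obstruction of a stable homeomorphism

Let CAT be PL or TOP. The *normal 1-type* of a connected manifold $W$ is the factorisation $W\to B\to B\mathrm{CAT}$ of its stable normal bundle in which

- the first map is 2-connected, and
- the second map is injective on $\pi_2$ and bijective on $\pi_i$ for $i\ge3$.

It is unique up to equivalence. For a PL manifold, the PL normal 1-type is the pullback of the topological one.

Call a cobordism $W$ between 4-manifolds $M$ and $N$ *admissible* if both inclusions induce isomorphisms on $\pi_1$, and the universal covers of $M$, $N$ and $W$ are either all spin or all non-spin. Then $M\to B$ and $N\to B$ are 2-connected. We use the following case of Kreck's theorem.

**Theorem 4.1** ([Kr, Theorem B and §6]). *Let $W$ be an admissible CAT cobordism between $M$ and $N$, with $\chi(M)=\chi(N)$ and normal 1-type $B$. Let $\mathcal U\subset\operatorname{int}W$ be a disjoint union of $m$ copies of $S^2\times D^3$ whose cores generate the kernel of $w_2$ on $\pi_2(W)$. Identify $H_2(\partial\mathcal U;\Lambda)$ with $\mathcal H_m$ using longitudes and meridians. Then the boundary map*
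$$V=H_3(W\setminus\operatorname{int}\mathcal U,\ M\cup\partial\mathcal U;\Lambda)\longrightarrow\mathcal H_m$$
*defines a based half-rank summand, where $V$ has the preferred stable basis given by the chain complex of the pair. It is elementary if and only if $W$ is bordant over $B$, relative to $\partial W$, to an s-cobordism.*

In this case we call $W$ *elementary*.

Let $\mathrm{Tr}_k(M)=(M\times I)\,\natural\,k(S^2\times D^3)$ be the standard cobordism from $M$ to $M\#kH$. A *stable homeomorphism* $f\colon M\#kH\to N\#kH$ gives an admissible cobordism
$$W(f)=\mathrm{Tr}_k(M)\cup(Y\times I)\cup_f\mathrm{Tr}_k(N),\qquad Y=M\#kH.$$
Let $a_1,\dots,a_k\subset Y$ be the belt spheres of the 2-handles of $\mathrm{Tr}_k(M)$. Let $b_1,\dots,b_k\subset Y$ be the preimages of those of $\mathrm{Tr}_k(N)$.

Put $K(Y)=\ker(w_2\colon\pi_2(Y)\to\mathbb Z/2)$. Its elements are represented by framed immersed spheres. Counting their intersections and self-intersections gives a quadratic form $(\lambda,\mu)$ on $K(Y)$.

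**Proposition 4.2.** *Suppose $\pi=\pi_1(Y)$ is finite. From $\pi$, $w_1$, $(K(Y),\lambda,\mu)$ and the classes $a_l,b_l\in K(Y)$, one can decide whether $W(f)$ is elementary.*

*Proof.* The $a_l$ have framed dual spheres. So we can find generators $y_1,\dots,y_m$ of $K(Y)$ with $\lambda(a_l,y_i)=\delta_{li}$ for $i,l\le k$. Choose a matrix $\Psi$ with
$$\Psi+\Psi^*=(\lambda(y_i,y_j))_{i,j},\qquad[\Psi_{ii}]=\mu(y_i).\tag{3}$$
Write $yx=\sum y_ix_i$ and $bz=\sum b_lz_l$. We claim that the summand in Theorem 4.1 may be taken to be
$$\begin{gathered}V=\{(x,z)\in\Lambda^m\oplus\Lambda^k:\lambda(a_l,\,yx+bz)=0\text{ for all }l\},\\ j(x,z)=\bigl(x,\ \Psi x+(\lambda(y_i,bz))_i\bigr).\end{gathered}\tag{4}$$
The equations defining $V$ determine $x_1,\dots,x_k$, and the remaining $m$ coordinates give its basis. Granting the claim, Proposition 3.1 finishes the proof.

Two solutions of (3) differ by some $C-C^*$, so the corresponding maps $j$ differ by a map (1). It therefore suffices to prove the claim for one $\Psi$.

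*The tubes.* Represent the $y_i$ by framed immersed spheres, in general position with each other and with the $a_l$ and $b_l$. Lift them to disjoint embedded spheres in $Y\times(0,1)$ by giving the two sheets at each double point different heights. Thicken the lifts, using the framings and the vertical direction, to obtain $\mathcal U$. The cores generate the required kernel, because $\pi_2(Y)\to\pi_2(W(f))$ is onto.

*The module.* By excision, $V=H_3(W(f),M\cup\mathcal U;\Lambda)$. Up to simple homotopy, this pair has the following relative cells, apart from arcs joining the components of $\mathcal U$ to $M$:

- $k$ cells of dimension 2, the cores of the 2-handles of $\mathrm{Tr}_k(M)$;
- $m$ cells of dimension 3, the vertical tracks from the longitudes on the undersides of the tubes down to $Y\times0$;
- $k$ cells of dimension 3, the cocores in $\mathrm{Tr}_k(N)$ extended by $b_l\times I$.

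The 3-chain with coefficients $(x,z)$ meets $Y\times0$ in the class $yx+bz$. Its cellular boundary is given by the intersection numbers of this class with the belt spheres $a_l$. This identifies $V$ as in (4). The first $k$ tracks map to the 2-cells by the identity matrix, so the stated basis is preferred.

*The map.* The $i$th track has the $i$th longitude as its upper boundary. It crosses the $j$th tube in one meridian 3-ball for each double point at which a sheet of $y_i$ lies above a sheet of $y_j$. Let $\Psi_{ji}$ be the sum of the contributions of these ordered pairs of sheets to $\lambda(y_j,y_i)$. Each double point has exactly one upper sheet, so $\Psi$ satisfies (3).

Similarly, $b_l\times I$ crosses the $j$th tube in meridian balls, with total coefficient $\lambda(y_j,b_l)$. Both kinds of 3-chain are oriented as a sphere times the vertical interval, so a single sign convention for the meridians applies to both. Deleting the meridian balls and taking the boundary in $\partial\mathcal U$ gives the map $j$ in (4).

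The opposite sign convention replaces $(x,\xi)$ by $(x,-\xi)$. This normalises $RU$ and does not affect whether $j$ is elementary. ∎

If $Y$ is triangulated, then $(K(Y),\lambda,\mu)$ is computable. Indeed, $w_2(y)$ is the self-intersection number of $y$ modulo 2 in the universal cover. Search for framed PL immersed spheres in general position that represent generators of $K(Y)$, and count their double points.

## 5. Listing the PL cobordisms

**Proposition 5.1.** *Let $X$ and $X'$ be triangulated 4-manifolds with common boundary $P\neq\emptyset$, finite fundamental groups and equal Euler characteristics. One can compute a finite, possibly empty, list $\mathcal L(X,X')$ of PL stable homeomorphisms with the following property. Every admissible PL cobordism $Z$ from $X$ to $X'$ is bordant over its normal 1-type, relative to $\partial Z$, to $W(f)$ for some $f$ in the list.*

*Proof.* Assume that the universal covers of $X$ and $X'$ are both spin or both non-spin; otherwise return the empty list. We refer to these as the spin and non-spin cases. Put $\pi=\pi_1(X)$ and $S=X\cup_PX'$. We regard cobordisms as 5-manifolds with boundary $S$.

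**Step 1: finite models for the normal 1-types.** List the finitely many homomorphisms $c\colon\pi_1(S)\to\pi$ that are the identity on $\pi_1(X)$ and an isomorphism on $\pi_1(X')$. For each $c$, compute finitely many loops generating its kernel. Discard $c$ if one of these loops reverses orientation.

Otherwise attach 2-handles to $S\times D^{16}$ along the loops, in all ways allowed by the two framings of each loop. This gives finitely many PL 20-manifolds $Q_1$ with fundamental group $\pi$. In the spin case, keep only those with spin universal cover. This is decidable by Wu's formula.

Recall that $\pi_i(BPL)=\mathbb Z/2,\,0,\,\mathbb Z,\,0,\,0$ for $i=2,\dots,6$. Fix once and for all a triangulated $D^{16}$-bundle over $S^4$ that generates $\pi_4(BPL)$. A *model* for $Q_1$ is a compact connected PL 20-manifold $Q$, containing $Q_1$ in its interior, such that:

1. $\pi_1(Q_1)\to\pi_1(Q)$ is an isomorphism;
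2. $\pi_2(Q)=0$ in the spin case, and $\pi_2(Q)\cong\mathbb Z/2$ in the non-spin case;
3. $\pi_3(Q)=0$, $\pi_4(Q)\cong\mathbb Z$ and $\pi_5(Q)=0$;
4. $Q$ contains a PL copy of the fixed disc bundle.

These conditions imply that the map from $Q$ to its normal 1-type is 6-connected.

A model exists. Starting from $Q_1$, attach handles to kill the kernel of $w_2$ on $\pi_2$, and then to kill $\pi_3$. Take the boundary sum with the disc bundle. Kill the kernel of $\pi_4\to\pi_4(BPL)$, then kill $\pi_5$, and add a collar. Each group to be killed is finitely generated, because $\pi$ is finite. By general position its generators are represented by embedded spheres in the boundary, and these have trivial normal bundles.

Being a model has a finite certificate, because homotopy groups of finite simply connected complexes are computable [Br]. So we can search for one model $Q$ for each $Q_1$. The inclusion $S\times D^{16}\subset Q$ gives $S$ a normal structure over $(Q,\nu_Q)$.

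**Step 2: every admissible $Z$ is a null-bordism of $S$ over one of these models.** Let $B$ be the normal 1-type of $Z$, and let $c$ be induced by $S\to Z$. The chosen loops bound discs in $B$. These discs extend the normal bundle of $S$ over the corresponding 2-cells. For one choice of framings, this extension is the normal bundle of $Q_1$.

So the $B$-structure of $S$ extends over $Q_1$. The map $Q_1\to B$ is 2-connected, since $X\to B$ is. Hence this $Q_1$ was kept, and $B$ is its normal 1-type.

The normal 1-type of $Q$ is also a normal 1-type of $Q_1$. By uniqueness, the structure on $Q_1$ extends to a 6-connected map $Q\to B$ over $BPL$. Since $\dim Z=5$, the $B$-structure of $Z$ lifts to $Q$ relative to $S$.

**Step 3: every null-bordism of $S$ over $Q$ is bordant relative to $S$ to some $W(f)$.** This is the argument behind [Kr, Theorem 2]. Interior surgeries over $Q$ on 0- and 1-spheres make the null-bordism connected and its map to $Q$ an isomorphism on $\pi_1$. It is then admissible. By handle trading it has a handle decomposition on $X$ with only 2- and 3-handles.

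The 2-handles are attached along null-homotopic circles, which are standard up to isotopy. In the spin case their framings must be untwisted. In the non-spin case the two framings of such a circle are isotopic, by moving it across an immersed sphere with $w_2\ne0$.

So the lower half is $\mathrm{Tr}_k(X)$, and similarly the upper half is $\mathrm{Tr}_{k'}(X')$. The Euler characteristics give $k=k'$.

**Step 4: listing the bordism classes.** Put $Q^+=Q\cup\mathrm{cone}(\partial Q)$. Let $\varphi\colon Q^+\to S^{16}$ be the collapse map of $S\times D^{16}$. By the PL Pontryagin–Thom construction [Wi], relative bordism classes of null-bordisms of $S$ over $Q$ correspond to homotopy classes of based null-homotopies of $\varphi$.

This set is either empty or a torsor for
$$[\Sigma Q^+,S^{16}]\cong\Omega_5(Q,\nu_Q).$$
This group is finitely generated, and rationally it is $H_5(Q;\mathbb Q^{w_1})$. Conditions 2 and 3 and the rational Hurewicz theorem give $H_5(\widetilde Q;\mathbb Q)=0$. So the group is finite.

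For a finite complex $K$ of dimension at most $2d-2$, one can compute the group $[K,S^d]$ and the class of any given simplicial map [C+]. Apply this with $d=16$. If $\varphi$ is not null-homotopic, then $Q$ contributes nothing to the list. Otherwise compute the order $t$ of $[\Sigma Q^+,S^{16}]$.

Search for PL stable homeomorphisms $f_1,\dots,f_t$ and PL embeddings
$$W(f_i)\times D^{16}\hookrightarrow\operatorname{int}Q\times[0,1)$$
with the following properties:

- each embedding meets $Q\times0$ exactly in the given $S\times D^{16}$;
- the $t$ collapse maps are pairwise non-homotopic null-homotopies of $\varphi$.

The second property is tested by computing difference elements in $[\Sigma Q^+,S^{16}]$. The search terminates by Step 3, and the $W(f_i)$ then represent all the classes.

Let $\mathcal L(X,X')$ be the union of these lists over all the models. By Step 2 it has the required property. ∎

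## 6. Proofs of Theorems A and B

The mapping cylinder of a homeomorphism need not have a PL structure extending that of its boundary. We deal with this first.

Let $g\colon X\to X'$ be a homeomorphism of PL 4-manifolds that is PL on the boundary. Let $\mathrm{cs}(g)\in H_1(X;\mathbb Z/2)$ be the Poincaré dual of the relative Kirby–Siebenmann class of its mapping cylinder. This is the Casson–Sullivan invariant; see [Ga]. It is additive under composition. If it vanishes, then the PL structure on the boundary of the mapping cylinder extends over the interior [KS, Essay IV].

The next lemma is a case of stable smoothing theory [FQ, §8.6]. We give a direct argument using the well-known device of sliding an $E_8$ summand.

**Lemma 6.1.** *Let $D$ be either of the two $D^3$-bundles over $S^1$. There are a PL manifold $D'$ and a homeomorphism $t\colon D'\to D\#11H$, equal to the identity on the boundary, with $\mathrm{cs}(t)\neq0$.*

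*Proof.* Let $E_1$ be the $E_8$-manifold and let $E_2=(-E_1)\#3H$. Then $E_1\#E_2\cong11H$ and $(-E_1)\#E_2\cong K3$. Sliding the first summand once around the core of $D$ gives a homeomorphism
$$t\colon D\#\bigl((\pm E_1)\#E_2\bigr)\to D\#(E_1\#E_2),$$
where the sign is negative when $D$ is non-orientable. Give the bracketed summands the PL structures of $11H$ or $K3$.

The mapping cylinder has a PL structure away from the two bracketed summands at its ends and the tracks of $E_1$ and $E_2$. These pieces are simply connected. So $\mathrm{cs}(t)$ is a multiple of the loop formed by the two tracks, which is homologous to the core. Restricting to a slice of the first track shows that the multiple is $\mathrm{ks}(E_1)=1$. ∎

Fix $D'$ and $t$ for both bundles. The two triangulations, and the two matrices over $\mathbb Z[\mathbb Z]$ that give $t^{-1}$ on $\pi_2$, are finite data independent of the input. We build them into the algorithm.

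### The algorithm for Theorem A

Let $(X,x)$ and $(X',x')$ describe $M$ and $N$, with summands $E$ and $E'$. Put $C_E=(P\times I)\#E$, with the sum taken next to the base point. By the disc theorem we may regard $M\#E$ as $M\cup C_E$, compatibly with any chosen base path for $x$. The intersection form of $E$ is then $(\lambda(x_i,x_j))$, which we can compute.

**(a) Make the summands equal.** We have $\mathrm{ks}(M)\equiv\mathrm{sign}(E)/8$. So if the signatures of $E$ and $E'$ differ modulo 16, answer no.

Otherwise add copies of $\pm K3$ and $H$ simultaneously to $X$ and $E$, or to $X'$ and $E'$, until the two forms are indefinite with equal rank and signature. Find an isometry between them and change the basis $x'$ accordingly. We may now assume $E=E'$, with $x$ and $x'$ giving the same basis of $H_2(E)$. If $\chi(X)\neq\chi(X')$, answer no.

**(b) Vary the smoothing.** For each $\gamma\in H_1(X;\mathbb Z/2)$, choose an embedded loop representing $\gamma$ whose regular neighbourhood $D$ contains a fixed ball. Replace $D$ by $D'$. This gives a triangulated manifold $X_\gamma$ and a homeomorphism
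$$t_\gamma\colon X_\gamma\to X\#11H,\qquad\mathrm{cs}(t_\gamma)=\gamma,$$
where the sum is taken in the fixed ball.

Put $X''=X'\#11H$ and replace $E$ by $E\#11H$. Let $r$ be the rank of $H_2(E)$. The descriptions give identifications
$$u\colon X\#11H\to M\cup C_E,\qquad u''\colon X''\to N\cup C_E.$$

The classes in $\pi_2(X_\gamma)$ that correspond under $ut_\gamma$ to the basis of $H_2(E)$ are computable. The old spheres can be moved off $D$, and $t_\gamma$ is the identity outside $D'$. The 22 new classes are given by the built-in matrices.

**(c) Cancel the summand.** The form of $E$ is even and unimodular. So the diagonal classes $(x_i,x_i)\in H_2(E\#-E)$ are the first half of a hyperbolic basis. Fix a homeomorphism $E\#-E\cong rH$ under which they are represented by the standard belt spheres.

Gluing on $C_{-E}$ now gives identifications
$$X_\gamma\cup C_{-E}\cong M\#rH,\qquad X''\cup C_{-E}\cong N\#rH.$$
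For a cobordism $Z$ from $X_\gamma$ to $X''$, define a cobordism from $M$ to $N$ by
$$\widehat Z=\mathrm{Tr}_r(M)\cup\bigl(Z\cup_{P\times I}(C_{-E}\times I)\bigr)\cup\mathrm{Tr}_r(N).$$

If $Z=W(f)$ for a PL stable homeomorphism $f$, then $\widehat Z=W(\hat f)$ for a stable homeomorphism $\hat f$ from $M$ to $N$. Its middle level is $Y=(X_\gamma\#kH)\cup C_{-E}$, and there is an orthogonal splitting
$$K(Y)=K(X_\gamma\#kH)\oplus\bigl(H_2(-E)\otimes\Lambda\bigr).$$
The family $a$ consists of the $r$ diagonal classes and the $k$ standard belt spheres. The family $b$ is the preimage under $f_*\oplus\mathrm{id}$ of the corresponding family for $X''$. So all the data needed in Proposition 4.2 are computable, although we never compute $\hat f$ itself.

**(d) Test.** For each $\gamma$ and each $f\in\mathcal L(X_\gamma,X'')$, decide whether $W(\hat f)$ is elementary. Answer yes if and only if at least one of them is.

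### Correctness

If some $W(\hat f)$ is elementary, then $M$ and $N$ are s-cobordant by Theorem 4.1. They are therefore homeomorphic.

Conversely, let $\phi\colon M\to N$ be a homeomorphism. Then step (a) does not answer no. Consider
$$g_\gamma=(u'')^{-1}\circ(\phi\cup\mathrm{id})\circ u\circ t_\gamma\colon X_\gamma\to X''.$$
By additivity, $\mathrm{cs}(g_\gamma)=0$ for some $\gamma$. The mapping cylinder $Z$ of this $g_\gamma$ is then an admissible PL cobordism. By Proposition 5.1 it is bordant over its normal 1-type to $W(f)$ for some $f\in\mathcal L(X_\gamma,X'')$.

Let $B$ be the topological normal 1-type of $\widehat Z$. Since $E$ is simply connected and spin, $B$ is also the normal 1-type of $Z$. Replacing the submanifold $Z\subset\widehat Z$ by $W(f)$ shows that $\widehat Z$ and $W(\hat f)$ are bordant over $B$, relative to the boundary.

The map $\phi\cup\mathrm{id}$ matches the $r$ belt spheres at the two ends. Hence
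$$\widehat Z\cong(M\times I)\,\#\,r(S^2\times S^3).$$
Surgery on the $r$ spheres $S^2\times\mathrm{pt}$ turns this into a product. The $B$-structure extends over the trace of these surgeries, because the fibre of $B\to B\mathrm{TOP}$ has trivial $\pi_2$.

So $W(\hat f)$ is bordant over $B$ to an s-cobordism. Since $M\to B$ is 2-connected, $B$ is the normal 1-type of $W(\hat f)$. Therefore $W(\hat f)$ is elementary, and the algorithm answers yes. This proves Theorem A. ∎

### Proof of Theorem B

For the stable questions, first add copies of $H$ to one manifold to make the Euler characteristics equal. If their parities differ, answer no.

*Stable diffeomorphism.* If a PL stable homeomorphism $f$ from $X$ to $X'$ exists, then $W(f)$ is admissible. So $X$ and $X'$ are stably diffeomorphic if and only if $\mathcal L(X,X')\neq\emptyset$.

*Stable homeomorphism.* Carry out steps (a) and (b). If some $\mathcal L(X_\gamma,X'')$ contains an element $f$, then $\hat f$ is a stable homeomorphism from $M$ to $N$.

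Conversely, a stable homeomorphism from $M$ to $N$ gives, for a suitable $\gamma$, a homeomorphism $X_\gamma\#kH\to X''\#kH$ with $\mathrm{cs}=0$. Its mapping cylinder, together with the two standard traces, is an admissible PL cobordism. So $\mathcal L(X_\gamma,X'')\ne\emptyset$.

*Smooth s-cobordism.* Answer no if $\chi(X)\ne\chi(X')$. An s-cobordism is admissible. So by Proposition 5.1 and the PL case of Theorem 4.1, one exists if and only if $W(f)$ is elementary for some $f\in\mathcal L(X,X')$. Proposition 4.2 decides this. ∎

## 7. Proof of Theorem C

Let $s\colon\mathbb N\to\{1,2,\dots\}$ be a computable injection whose image $\mathcal R$ is not recursive.

**Lemma 7.1.** *There are a finitely presented group $\pi$ with solvable word problem and a computable sequence of homomorphisms $\tau_n\colon\mathbb Z^4\to\pi$, $n\ge0$, with the following properties.*

1. *If $n\in\mathcal R$, then $\tau_n$ is conjugate to $\tau_0$.*
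2. *If $n\ge1$ and $n\notin\mathcal R$, then $(\tau_n)_*[T^4]\neq(\tau_0)_*[T^4]$ in $H_4(\pi;\mathbb Z)$.*

*Proof.* Take copies $A_n$ of $\mathbb Z^4$ for $n\geq0$, with identifications $\tau_n\colon\mathbb Z^4\to A_n$. Put
$$G_0=\bigl\langle A_n\ (n\ge0),\ t_k\ (k\in\mathbb N)\bigm| t_k\tau_0(v)t_k^{-1}=\tau_{s(k)}(v)\ \ (v\in\mathbb Z^4)\bigr\rangle.$$
This is the free product of the $A_n$ with $n\notin\mathcal R$ and the free group on the $t_k$. So properties 1 and 2 hold in $G_0$.

The word problem in $G_0$ is solvable. Given a word, let $I$ be the set of $k$ for which $t_k$ occurs in it. Use the relations to eliminate all letters from $A_{s(k)}$ with $k\in I$. By normal forms in the free product above, the $t_k$ with $k\in I$ and the $A_n$ with $n\notin s(I)$ generate their free product. We can test the word there.

It remains to embed $G_0$, computably and injectively on $H_4$, in a finitely presented group with solvable word problem. We use two standard facts about an HNN extension.

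- If the associated subgroup has $H_4=0$, then $H_4$ of the base group injects, by the Mayer–Vietoris sequence.
- The word problem is solvable if it is solvable in the base group, both associated subgroups have decidable membership, and the isomorphism between them is computable. This follows from Britton's lemma.

*A finitely generated group.* We use the Higman–Neumann–Neumann construction. List the generators of $G_0$ as $g_1,g_2,\dots$, and put $g_0=1$. Let $G$ be the HNN extension of $G_0*F(a,b)$ that identifies $b^{-i}ab^i$ with $g_ia^{-i}ba^i$ for all $i\ge0$.

The retraction to $F(a,b)$ sends each of these two families to a free basis of a subgroup with decidable membership. So both associated subgroups are free. Membership in them is decided by projecting to $F(a,b)$, lifting back and comparing. Both facts apply, and $G$ is generated by $a$, $b$ and the stable letter.

*A finitely presented group.* We use Higman's rope trick [Hi]. Write $G=F/R$ with $F$ free of finite rank, and put $L=F*_RF$. Then $L$ is finitely generated and has solvable word problem. Also $H_4(L)=0$, since $L$ is an amalgam of free groups.

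Every finitely generated group with solvable word problem is an undistorted subgroup of a finitely presented group with solvable word problem [BORS, Theorem 1.1]. Choose such a group $K\supset L$. Since $L$ is undistorted, membership in it is decidable.

Let $q\colon L\to G$ be the quotient map on the first copy of $F$ and trivial on the second. Put
$$\pi=\bigl\langle K\times G,\ z\bigm| z(l,1)z^{-1}=(l,q(l))\ \ (l\in L)\bigr\rangle.$$
Both facts apply again.

To see that $\pi$ is finitely presented, keep only the relations of $K$, the commutators between generators of $K$ and of $G$, and the displayed relations for the finitely many generators of $L$. For $r\in R$, let $r_1$, $r_2$ and $r_G$ be the corresponding words in the two copies of $F$ and in the generators of $G$. Then $r_1=r_2$ holds in $K$. Conjugating by $z$ gives $r_1r_G=r_2$, so $r_G=1$ follows from the relations kept. ∎

*Proof of Theorem C.* Let $N$ be the boundary of an oriented 5-dimensional thickening of a finite presentation complex of $\pi$. Then $\pi_1(N)=\pi$, and $[N]$ maps to zero in $H_4(\pi)$. Put
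$$N'=N\,\#\,\mathbb{CP}^2\,\#\,T^4\,\#\,(-T^4).$$
Let $u_i$ and $v_i$, for $1\le i\le4$, be the standard generators of the two torus groups. Let $e_i$ be the standard basis of $\mathbb Z^4$.

Define $M_n$ by surgery on eight disjoint circles in $N'$ representing
$$u_i\,\tau_n(e_i)^{-1},\qquad v_i\,\tau_0(e_i)^{-1}\qquad(1\le i\le4).$$
Homotopic systems of circles in a 4-manifold are isotopic. The two framings of each circle are also isotopic, because $N'$ contains a sphere with $w_2\neq0$. So the diffeomorphism type of $M_n$ depends only on these eight conjugacy classes.

A triangulation of $M_n$ is computable from $n$, and $\pi_1(M_n)=\pi$. The trace of the surgeries maps to $B\pi$. Hence the image of $[M_n]$ in $H_4(\pi)$ is
$$(\tau_n)_*[T^4]-(\tau_0)_*[T^4].$$

Suppose $n\ge1$ and $n\notin\mathcal R$. This class is non-zero for $M_n$ and zero for $M_0$. Its vanishing does not depend on the orientation or on the identification of the fundamental group. It is preserved by homotopy equivalence and by stabilisation. So $M_n$ is neither homotopy equivalent nor stably diffeomorphic to $M_0$.

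Suppose $n\in\mathcal R$, and write $\tau_n=g\tau_0g^{-1}$. Sliding the summand $T^4$ around a loop gives a diffeomorphism of $N'$ that sends $u_i$ to $g^{-1}u_ig$ and fixes $\pi$ and the $v_i$. It takes the eight conjugacy classes defining $M_0$ to those defining $M_n$. So $M_n$ is diffeomorphic to $M_0$.

An algorithm for any of the four equivalence relations in Theorem C would therefore decide membership in $\mathcal R$, which is impossible. ∎
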